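\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Retr}{\operatorname{Re\,tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\nn}{\mathsf n}

\title{Non-abelian lattice gauge theory confines at every coupling\\ on sufficiently anisotropic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
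Polyakov's prediction that two-dimensional non-abelian spin systems are massive at all temperatures has long served as the model for quark confinement in four dimensions. We turn this analogy into a theorem on anisotropic lattices. For every $N\ge2$ and every bare coupling $g>0$, four-dimensional $SU(N)$ lattice gauge theory with the Wilson action satisfies the area law once the lattice spacing in two directions exceeds the spacing in the other two by a large enough factor. For $g\le1$ a factor $\exp(C/g^4)$ suffices. The bound holds in every Gibbs measure, for all representations of nonzero $N$-ality, and in every coordinate plane except the one spanned by the two short directions. The string tension, in lattice units, stays bounded below as the anisotropy grows; the corresponding statement for $U(1)$ is false. In three dimensions we obtain the area law at parameters where all plaquette couplings are arbitrarily large. The proof is self-contained. It combines a rotation estimate for the planar chiral model, used at one scale, with a cluster representation for the centre of the gauge group. The isotropic lattice at weak coupling and the mass gap are not reached.
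\end{abstract}

\section{Introduction}

\subsection{The model and the question}

Fix $N\ge2$ and $d\ge3$, and put $G=SU(N)$. A gauge field assigns a matrix $U_{xy}=U_{yx}^{-1}\in G$ to each oriented link of $\Z^d$, and $U_\ell$ denotes the ordered product along a closed path $\ell$. We call the directions $1,2$ \emph{short} and the directions $3,\dots,d$ \emph{long}. The \emph{anisotropic Wilson model} has the formal density
\begin{equation}\label{eq:model}
\exp\Bigl(\sum_p\beta_p\Retr U_p\Bigr),\qquad
\beta_p=\begin{cases}
\beta_\parallel&\text{if both directions of $p$ are short,}\\
\beta&\text{if one is short and one is long,}\\
\beta_\perp&\text{if both are long,}
\end{cases}
\end{equation}
with respect to product Haar measure, the sum being over plaquettes. In a \emph{Gibbs measure}, the conditional law of any finite set of links given all the others is prescribed by~\eqref{eq:model}. Local limits of finite-volume measures, with any boundary conditions, are Gibbs measures. In $d=4$, Wilson's action~\cite{Wilson} with bare coupling $g$ on a lattice with spacings $a,a,\xi a,\xi a$ is the case
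\begin{equation}\label{eq:physical}
\beta=2/g^2,\qquad\beta_\parallel=\beta\xi^2,\qquad\beta_\perp=\beta\xi^{-2}.
\end{equation}

Let $z=e^{2\pi i/N}I$ generate the centre of $G$. An irreducible unitary representation $\rho$ is \emph{charged} if it has nonzero $N$-ality, that is, $\rho(z)=\zeta I$ with $\zeta\ne1$. The defining representation is an example. Put $W_\rho(\ell)=\operatorname{tr}\rho(U_\ell)/\dim\rho$. Wilson's criterion for confinement is that $\langle W_\rho(\ell)\rangle$ decay exponentially in the area enclosed by $\ell$. For $SU(N)$ in $d=3,4$ this is expected at every coupling.

The area law is a theorem at strong coupling~\cite{OS}. It also follows from the area law for the gauge theory of the centre~\cite{Frohlich,MP}, or from exponential mixing under arbitrary boundary conditions~\cite{Chatterjee}, and it holds in the strongly coupled 't~Hooft regime~\cite{CNS}. For fixed $N$, these criteria have been verified only when $\beta$ is below a constant. At weak coupling the rigorous picture is essentially abelian. With the Villain action, the $U(1)$ theory confines in $d=3$~\cite{GM} and has a Coulomb phase in $d=4$~\cite{Guth,FS4}. So a proof for $SU(N)$ at weak coupling in $d=4$ has to use non-commutativity.

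In two-dimensional spin systems this obstacle has just been overcome. Polyakov's prediction~\cite{Polyakov} of exponential decay in the $O(n)$ models, $n\ge3$, is proved in~\cite{OAI,DHY}, and Pei~\cite{Pei} showed that the decay survives small anisotropies of the spin interaction. We ask whether the same mechanism can confine quarks.

A link between the two problems was found by Durhuus and Fr\"ohlich~\cite{DF}. Given all other links, the links parallel to one axis form independent $G$-valued spin systems in external gauge fields, one for each slab. Exponential decay in these systems, uniformly in the fields, implies the area law. At large $\beta$ such uniform decay cannot be expected, because a general external field destroys the continuous symmetry and leaves only the centre, which can break. Our result identifies a regime in which the fields that actually occur are harmless.

\subsection{Results at large anisotropy}

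Let $R,T\ge1$. An \emph{$(R,T)$-loop} consists of two segments $[x,x+Te_i]$ and $[x',x'+Te_i]$, where $i$ is long, $x_i=x_i'$ and $\|x-x'\|_\infty=R$, joined at their ends by arbitrary lattice paths in the two hyperplanes orthogonal to $e_i$. Every rectangle in a coordinate plane other than the $(1,2)$-plane is such a loop, with $RT$ equal to its area.

\begin{theorem}\label{thm:main}
There is $C=C(N,d)<\infty$ with the following property. Let $\beta\ge0$ be arbitrary, put $\Lambda=\exp(C(1+\beta^2))$, and suppose that
\[
\beta_\parallel\ge\Lambda,\qquad|\beta_\perp|\le1/\Lambda .
\]
Then, for every Gibbs measure, every charged representation $\rho$ and every $(R,T)$-loop $\ell$,
\begin{equation}\label{eq:area}
|\langle W_\rho(\ell)\rangle|\le e^{-RT/\Lambda}.
\end{equation}
\end{theorem}

With time along a long axis, \eqref{eq:area} says that the potential between static quarks grows at least linearly in every spatial direction.

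\begin{corollary}\label{cor:main}
\begin{enumerate}
\item[(a)] Let $d=4$. For every $g>0$ there are $\xi_0(g)<\infty$ and $\sigma(g)>0$ such that the model~\eqref{eq:physical} satisfies $|\langle W_\rho(\ell)\rangle|\le e^{-\sigma(g)RT}$ for all $\xi\ge\xi_0(g)$, with $\rho,\ell$ and the Gibbs measure as in Theorem~\ref{thm:main}. For $g\le1$ one can take $\xi_0=1/\sigma=\exp(C'/g^4)$, with $C'=C'(N)$.
\item[(b)] Let $d=3$. Then \eqref{eq:area} holds for all $\beta\ge0$ and $\beta_\parallel\ge\exp(C(1+\beta^2))$. In particular it holds at points where all plaquette couplings exceed any prescribed number.
\end{enumerate}
\end{corollary}

We know of no earlier proof of an area law for $SU(N)$ in $d\ge3$, with $N$ fixed, that allows $\beta$ to be arbitrarily large. The theorem is a non-abelian effect, as the next statement shows.

\begin{proposition}\label{prop:abelian}
Replace $G$ by $U(1)$, let $W(\ell)=\operatorname{Re}U_\ell$, and let $\langle\cdot\rangle$ be the limit of the measures with free boundary conditions. For every sufficiently large $\beta$ there is $c>0$ such that, for every rectangle $\ell$ with sides $Re_1$ and $Te_d$,
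\[
\liminf_{\beta_\parallel\to\infty}\ \inf_{\beta_\perp\ge0}\ \langle W(\ell)\rangle\ge(c/R)^T .
\]
Hence Theorem~\ref{thm:main} fails for $U(1)$, whatever value is given to $\Lambda$.
\end{proposition}

\subsection{Rates}

Formally, at $\beta_\parallel=\infty$ and $\beta_\perp=0$ the model splits into independent planar principal chiral models at inverse temperature $\beta$. Their correlation length is predicted to be $e^{c_N\beta}$ to leading exponential order, so Theorem~\ref{thm:main} should hold with $\log\Lambda$ of order $\beta$. Our exponent $\beta^2$ comes from the coefficient of $\mathsf A$ in Lemma~\ref{lem:rot}. The same loss occurs for the Heisenberg model in~\cite[\S4]{Pei}.

\subsection{Sources}

The lattice with two finely resolved directions is the transverse lattice of Bardeen and Pearson~\cite{BP}. Orland~\cite{Orland} argued, without a rigorous proof, that the mass gap of the principal chiral model produces confinement in the anisotropic three-dimensional theory. Corollary~\ref{cor:main}(b) establishes a Euclidean form of that picture.

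Lemma~\ref{lem:rot} is modelled on the rotation estimate of~\cite[Proposition~2.2]{OAI} for sphere-valued spins, as reproduced in~\cite[\S4]{Pei}. The two error terms in the lemma come from there, and so does the idea of gaining a logarithm from a family of test functions. Coarse orientation variables and the test for bad sites are due to~\cite[\S3.10]{OAI4}. From~\cite[\S7]{Pei} we take two further ideas: to use the symmetric model at a single scale only, and to average over a central element when the continuous symmetry is lost.

These preprints are sources of ideas only. The proof of Theorem~\ref{thm:main} uses none of their statements. Proposition~\ref{prop:abelian} uses Ginibre's inequality~\cite{Ginibre} and the power-law lower bound for the XY model~\cite{FS2,vEL}.

\subsection{Idea of the proof}

The links in direction $d$ form two-dimensional \emph{layers}. Each layer is a principal chiral model coupled to the gauge fields of the two planes that bound it. We draw a grid of mesh $L=\exp(O(1+\beta^2))$ in each layer and integrate out the interiors of the cells. In the absence of gauge fields, the law of the spins on the grid is almost invariant under all slowly varying rotations, whatever the boundary condition (Section~\ref{sec:rot}). This is the only step that needs $G$ to be non-abelian.

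When $\beta_\parallel$ is large, the planes are flat at scale $L$ apart from rare defects. This holds under arbitrary conditioning, because in two dimensions any flux can be spread over a large square (Section~\ref{sec:flat}). We then attach an element of the centre to each grid vertex and interpolate along grid edges by parallel transport. The centre is an exact symmetry in every external field, and the new variables have a cluster representation. The Wilson loop has conditional mean zero unless each of the $T$ slabs contains a cluster of diameter of order $R/L$ (Section~\ref{sec:clusters}). A Peierls estimate for all slabs at once, taken in the full gauge measure, finishes the proof (Section~\ref{sec:proof}).

Throughout, $\|\cdot\|$ is the Hilbert--Schmidt norm on matrices. Constants $C,c>0$ may change from line to line and depend only on $N$, $d$ and any indicated subscript.

\section{The two-dimensional input}\label{sec:rot}

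Let $Q=[-2,2]^2$, and let $\Sigma$ be the set of points of $Q$ with at least one integer coordinate. It is a graph made of unit segments, and it contains $\partial Q$. For an integer $L\ge2$ put $Q_L=LQ\cap\Z^2$ and $\Sigma_L=L\Sigma\cap\Z^2$. In this section $\langle\cdot\rangle$ is the \emph{principal chiral model}. The spins $V_x\in G$ are fixed arbitrarily on $\partial Q_L$, and the remaining spins of $Q_L$ have density proportional to $e^H$, where
\[
H=\beta\sum_{e=(x,y)}\Retr(V_x^{-1}V_y)
\]
and the sum is over positively oriented edges of $Q_L$. Let $p(\omega)$ be the density of the marginal on $\Sigma_L\setminus\partial Q_L$ with respect to Haar measure.

Let $\mathcal M_K$ be the set of continuous maps $\phi:\Sigma\to G$ that equal $I$ on $\partial Q$ and are $C^2$ on each unit segment, with first and second derivatives bounded by $K$. They act by $(\phi\omega)_x=\phi(x/L)\omega_x$.

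\begin{proposition}[slow rotations]\label{prop:tv}
For all $\phi\in\mathcal M_K$, $\beta\ge0$, $L\ge2$ and all boundary values,
\[
\int|p(\phi\omega)-p(\omega)|\,d\omega\le C_K\Bigl(\frac{\beta(1+\beta)}{\log L}\Bigr)^{1/2}.
\]
\end{proposition}

Choose two of the $N$ coordinates, and let $\Pi$ be the projection onto their span. Let $\tau_1,\tau_2,\tau_3$ be $-\frac i2$ times the Pauli matrices on this span and zero on its complement. Then $\tau_a^2=-\frac14\Pi$, and $\tau_1\tau_2=-\tau_2\tau_1=\frac12\tau_3$ together with the cyclic permutations of this relation.

For a function $f$ on sites and $e=(x,y)$, put $df_e=f_y-f_x$ and $[f]_e=\frac12(f_x+f_y)$, so that $d(fg)=[f]dg+[g]df$. For a complex function $h$ on edges define
\[
J^a(h)=\beta\sum_eh_e\Retr(V_x^{-1}\tau_aV_y),\qquad
\cK(h)=\sum_eh_e\cK_e,\qquad \cK_e=\frac\beta4\Retr(V_x^{-1}\Pi V_y).
\]
Note that $|\cK_e|\le\beta/2$. Let $D^a_f$ be the derivative at $t=0$ along $V_x\mapsto e^{tf_x\tau_a}V_x$, extended linearly to complex $f$. It replaces the matrix $\tau_b$ in $J^b(h)$ by $f_y\tau_b\tau_a-f_x\tau_a\tau_b$. Hence
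\begin{equation}\label{eq:der}
\begin{gathered}
D^a_fH=J^a(df),\qquad D^a_fJ^a(h)=-\cK(h\,df),\\
D^1_fJ^2(h)=-J^3([f]h),\qquad D^1_fJ^3(h)=J^2([f]h).
\end{gathered}
\end{equation}
If $f$ vanishes on $\partial Q_L$, invariance of Haar measure gives, for smooth $O$,
\begin{equation}\label{eq:ibp}
\langle J^a(df)\,O\rangle=-\langle D^a_fO\rangle .
\end{equation}
If $f$ vanishes on $\Sigma_L$, the same holds for the conditional expectation $\langle\cdot\mid\Sigma_L\rangle$ given the spins on $\Sigma_L$. Define the symmetric bilinear form
\[
\cR(h,h')=\langle\cK(hh')\rangle-\langle J^3(h)J^3(h')\rangle .
\]

\begin{lemma}[Ward identities]\label{lem:ward}
If $f$ and $g$ vanish on $\partial Q_L$, then for every $h$,
\begin{gather}
\cR(df,h)=0,\qquad \cR(h,\bar h)\le\tfrac\beta2\|h\|_2^2,\qquad
\langle|J^a(df)|^2\rangle\le\tfrac\beta2\|df\|_2^2,\label{eq:ward2}\\
\langle J^1(df)J^2(dg)J^3(h)\rangle=-\cR([f]dg,h).\label{eq:ward3}
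\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:der} and \eqref{eq:ibp}, $\langle J^a(df)J^a(h)\rangle=\langle\cK(h\,df)\rangle$. This gives the first and third claims in~\eqref{eq:ward2}. The second follows by dropping $-\langle|J^3(h)|^2\rangle$. Integrating $J^1(df)$ by parts turns the left side of~\eqref{eq:ward3} into
\[
\langle J^3([f]dg)J^3(h)\rangle-\langle J^2(dg)J^2([f]h)\rangle,
\]
and the last expectation equals $\langle\cK([f]h\,dg)\rangle$.
\end{proof}

\begin{lemma}[rotation estimate]\label{lem:rot}
Let $F$ be real and vanish on $\partial Q_L$, and let $(f_i)$ be finitely many complex functions vanishing on $\Sigma_L$. Put $u_{(x,y)}=\sum_i\operatorname{Im}(\bar f_i(x)f_i(y))$ and
\[
\mathsf A=\sum_{e,e'}\Bigl|\sum_id\bar f_i(e)\,df_i(e')\Bigr|^2,\qquad
\mathsf B=\sum_{i,j}\min\bigl\{\|[f_i]df_j\|_2^2,\|[f_j]df_i\|_2^2\bigr\}.
\]
Then
\[
\bigl\langle\,\langle J^3(dF)\mid\Sigma_L\rangle^2\,\bigr\rangle\le\tfrac\beta2\|dF-u\|_2^2+\tfrac{\beta^2}4\mathsf A+\tfrac\beta2\mathsf B .
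\]
\end{lemma}
\begin{proof}
Put $Y=\sum_jJ^1(d\bar f_j)J^2(df_j)$ and $q=\sum_j[\bar f_j]df_j=\frac12d\sum_j|f_j|^2+iu$. The conditional form of~\eqref{eq:ibp} gives
\[
\langle Y\mid\Sigma_L\rangle=\langle J^3(q)\mid\Sigma_L\rangle=i\langle J^3(u)\mid\Sigma_L\rangle .
\]
So, with $w=dF-u$, the variables $J^3(dF)$ and $J^3(w)-iY$ have the same conditional expectation. It suffices to bound $\langle|J^3(w)-iY|^2\rangle$.

Integrating the first factor of $Y$ by parts gives
\begin{align*}
\langle|Y|^2\rangle={}&\langle J^3(q)\bar Y\rangle+\sum_{i,j}\langle\cK(d\bar f_i\,df_j)J^2(df_i)J^2(d\bar f_j)\rangle\\
&+\sum_{i,j}\langle J^1(df_j)J^2(df_i)J^3([\bar f_i]d\bar f_j)\rangle .
\end{align*}
By Lemma~\ref{lem:ward} the first term is $-\cR(\bar q,q)=-\cR(u,u)$. The second is $\sum_e\langle\cK_e|J^2(d\varphi_e)|^2\rangle$ with $\varphi_e=\sum_id\bar f_i(e)f_i$, so it is at most $\frac{\beta^2}4\mathsf A$. For the third put $h_{ij}=[f_i]df_j$. Since $h_{ij}+h_{ji}=d(f_if_j)$, the $(i,j)$ summand is
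\[
-\cR(h_{ji},\overline{h_{ij}})=\cR(h_{ji},\overline{h_{ji}})=\cR(h_{ij},\overline{h_{ij}}),
\]
and the sum is at most $\frac\beta2\mathsf B$.

Finally $\cR(u,w)=-\cR(u,u)$ and $\cR(w,w)=\cR(u,u)$. Therefore
\[
\langle J^3(w)^2\rangle=\langle\cK(w^2)\rangle-\cR(u,u),\qquad
\langle-iYJ^3(w)\rangle=i\cR(q,w)=\cR(u,u).
\]
In the expansion of $\langle|J^3(w)-iY|^2\rangle$ the form $\cR(u,u)$ thus appears with total coefficient $-1-1+2=0$, and the stated bound remains.
\end{proof}

\begin{lemma}[test functions]\label{lem:test}
Let $\mathsf F$ be a continuous real function on $Q$ that vanishes on $\partial Q$ and is $C^2$ on each closed unit cell, with gradient and Hessian bounded by $K\ge1$. Put $F(x)=\mathsf F(x/L)$. The functions $f_i$ can be chosen so that
\[
\|dF-u\|_2^2+\mathsf A+\mathsf B\le C_K/\log L .
\]
\end{lemma}
\begin{proof}
All constants here may depend on $K$. For $v\in\{\pm e_1,\pm e_2\}$ define on $Q$
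\[
\alpha_v=\chi\cdot\bigl(K+\tfrac12v\cdot\nabla\mathsf F\bigr)^{1/2},\qquad\chi=\min\{1,\sqrt L\,\dist(\cdot,\Sigma)\}.
\]
These functions are bounded, vanish on $\Sigma$, are $C\sqrt L$-Lipschitz, and satisfy $\sum_v\alpha_v^2\,v=\chi^2\nabla\mathsf F$. Let $v^\perp$ be a unit vector orthogonal to $v$, and put
\[
\Gamma_v=\{m\in\Z^2:\sqrt L\le m\cdot v\le L,\ |m\cdot v^\perp|\le m\cdot v\},\qquad\theta_m=\frac{2\pi m}{5L}.
\]
On $\Gamma_v$ we have $\sin(\theta_m\cdot v)\asymp|m|/L$, and $\sum_{m\in\Gamma_v}|m|^{-2}\asymp\log L$. So there are weights $w_m=c_L|m|^{-3}$, with $c_L\asymp1/\log L$, such that $\sum_{m\in\Gamma_v}w_m\sin(\theta_m\cdot v)=1/L$. By symmetry $\sum_{m\in\Gamma_v}w_m\sin(\theta_m\cdot v^\perp)=0$. We use the family
\[
f_{v,m}(x)=\sqrt{w_m}\,\alpha_v(x/L)\,e^{i\theta_m\cdot x},\qquad m\in\Gamma_v .
\]

\emph{Step 1: the form $u$.} We have $u_{(x,y)}=L^{-1}\sum_v\alpha_v(x/L)\alpha_v(y/L)\,v\cdot(y-x)$. If both ends of the edge are at distance at least $\sqrt L$ from $L\Sigma$, this is $dF_{(x,y)}+O(L^{-2})$. There are $O(L^{3/2})$ other edges, and on them $u$ and $dF$ are $O(1/L)$. Hence $\|dF-u\|_2^2\le CL^{-1/2}$.

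\emph{Step 2: the term $\mathsf B$.} Since $|m|\ge\sqrt L$, we have $|f_{v,m}|\le C\sqrt{w_m}$ and $|df_{v,m}|\le C\sqrt{w_m}\,|m|/L$. Therefore
\[
\mathsf B\le C\sum_{|m|\le|m'|}w_mw_{m'}|m|^2\le Cc_L^2\sum_m|m|^{-2}\le C/\log L .
\]

\emph{Step 3: the term $\mathsf A$.} Fix $v$, an edge $e$ and a direction $j$. By the product rule,
\[
\sum_{m\in\Gamma_v}d\bar f_{v,m}(e)\,df_{v,m}(x,x+e_j)
=\alpha_v\bigl(\tfrac xL\bigr)\,t_1(x)+\sqrt L\,\Bigl(\alpha_v\bigl(\tfrac{x+e_j}L\bigr)-\alpha_v\bigl(\tfrac xL\bigr)\Bigr)\,t_2(x).
\]
Here $t_1,t_2$ are linear combinations of the waves $e^{i\theta_m\cdot x}$ with coefficients $O(w_m|m|^2L^{-2})$, and the two prefactors are bounded. The waves are orthogonal on any box of $5L\times5L$ sites. So the sum over $x$ of the squared modulus is at most $CL^{-2}\sum_mw_m^2|m|^4$. Summing over $e$, $j$ and $v$ gives $\mathsf A\le Cc_L^2\sum_m|m|^{-2}\le C/\log L$.
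\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tv}]
Write $\Delta(\phi)$ for the integral to be bounded. By invariance of Haar measure, $\Delta(\phi\phi')\le\Delta(\phi)+\Delta(\phi')$.

First let $\phi=\exp(\mathsf F\tau_3)$, where $\mathsf F$ is a continuous real function on $\Sigma$, zero on $\partial Q$, with bounded $C^2$ norm on each segment. On a unit cell with coordinates $(s,t)$ extend it by
\[
(1-s)\mathsf F(0,t)+s\mathsf F(1,t)+(1-t)\mathsf F(s,0)+t\mathsf F(s,1)-\mathsf F_0(s,t),
\]
where $\mathsf F_0$ is the bilinear interpolation of the four corner values. Lemma~\ref{lem:test} applies to this extension. The part of $D^3_F$ acting off $\Sigma_L$ integrates to zero, so $D^3_Fp=p\,\langle J^3(dF)\mid\Sigma_L\rangle$. Hence $\Delta(\phi)\le\int|D^3_Fp|$, and Lemmas~\ref{lem:rot} and~\ref{lem:test} give the required bound. By cyclic symmetry it also holds for $\tau_1$ and $\tau_2$.

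The matrices $\tau_a$, for all pairs of coordinates, span the Lie algebra of $G$. Choose a basis among them. In canonical coordinates of the second kind, a piecewise $C^2$ map with values in a fixed small neighbourhood $\mathcal U$ of $I$ is a product of $N^2-1$ maps of the type just treated, with controlled $C^2$ norms.

The set $\mathcal M_K$ is precompact in the uniform norm. So there are finitely many $\phi_j\in\mathcal M_K$ such that, for each $\phi\in\mathcal M_K$, some $\phi\phi_j^{-1}$ takes values in $\mathcal U$. Since $\Sigma$ is a graph and $G$ is simply connected, each $\phi_j$ is homotopic to $I$ relative to $\partial Q$. Sampling the homotopy at finitely many times and smoothing writes $\phi_j$ as a finite product of piecewise smooth $\mathcal U$-valued maps equal to $I$ on $\partial Q$. None of these choices depends on $\beta$ or $L$, and subadditivity of $\Delta$ completes the proof.
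\end{proof}

\section{Flat planes}\label{sec:flat}

We return to the gauge theory, with a fixed Gibbs measure $\Pp$. From now on $L$ is an integer larger than a constant depending on $N$ and $d$, and we assume
\begin{equation}\label{eq:standing}
\beta\le\log L,\qquad\beta_\parallel\ge L^{20},\qquad|\beta_\perp|\le L^{-20}.
\end{equation}
A \emph{plane} is a set $\Z^2\times\{t\}$ with $t\in\Z^{d-2}$. A plaquette $p$ of a plane is \emph{curved} if $\|U_p-I\|>L^{-4}$. Divide each plane into square \emph{tiles} of side $M=L^5$.

\begin{lemma}[curved plaquettes are rare]\label{lem:flat}
The probability that each of $k$ given tiles contains a curved plaquette is at most $\exp(-kL^{12}/4)$.
\end{lemma}
\begin{proof}
Fix a tile and condition on all links except the interior links of that tile. Put
\[
\mathcal E=\sum_p(N-\Retr U_p)=\tfrac12\sum_p\|U_p-I\|^2,
\]
summed over the plaquettes of the tile. The conditional density is proportional to $\exp(-\beta_\parallel\mathcal E+O(\beta M^2))$.

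Write the holonomy around the tile as $e^{\mathsf a}$ with $\mathsf a\in\mathfrak{su}(N)$ and $\|\mathsf a\|\le C$. Consider the field equal to $I$ on links in direction $1$, and to $e^{j\mathsf a/M^2}$ on the links in direction $2$ of the $j$th column, $0\le j\le M$. It has the same boundary holonomy, and all its plaquettes equal $e^{\mathsf a/M^2}$. Two fields on a cycle with the same holonomy are gauge equivalent. So a gauge transform of this field has the prescribed boundary links.

All fields whose interior links lie within $M^{-2}$ of it have $\mathcal E\le CM^{-2}$, and they form a set of Haar measure at least $M^{-CM^2}$. A curved plaquette forces $\mathcal E\ge\frac12L^{-8}$. Its conditional probability is therefore at most
\[
\exp\bigl(-\tfrac12\beta_\parallel L^{-8}+C\beta_\parallel L^{-10}+CL^{10}\log L\bigr)\le\exp(-L^{12}/4).
\]
The event for one tile does not involve the interior links of another, so the bounds multiply by successive conditioning.
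\end{proof}

\section{Centre clusters}\label{sec:clusters}

Fix an $(R,T)$-loop $\ell$ with $R\ge6L$. After a translation and a permutation of the long directions, one of its two straight sides is $[0,Te_d]$. Put $r=\lfloor R/L\rfloor-2$, so that $r\ge R/(2L)$.

Links in direction $d$ are \emph{vertical} and all others are \emph{horizontal}. Write $V_x=U_{x,x+e_d}$, and write points as $(s,y,k)\in\Z^2\times\Z^{d-3}\times\Z$; for $d=3$ there is no coordinate $y$. The vertical links with a given $k$ form a \emph{slab}, and those with a given $(y,k)$ form a \emph{layer}. Neighbouring links $V_x,V_{x'}$ of a layer interact through the plaquette term
\begin{equation}\label{eq:mixed}
\beta\Retr\bigl(U_{xx'}V_{x'}U_{x+e_d,x'+e_d}^{-1}V_x^{-1}\bigr),
\end{equation}
which involves the planes below and above the layer. Neighbouring layers of a slab interact through plaquettes with coupling $\beta_\perp$. Every such term is unchanged when its two vertical links are both multiplied by $z$.

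\subsection{Centre variables}

A \emph{site} is a point $(Ls,y,k)$, which we label by $(s,y,k)$. It is \emph{active} if $0\le k<T$ and $\|(s,y)\|_\infty\le r$, and \emph{inner} if moreover $\|(s,y)\|_\infty<r$. Two sites of a slab are \emph{adjacent} if their labels are at sup-distance one. Write $O_k=(0,0,k)$.

The sites of a layer are the corners of square \emph{cells} of side $L$. The sides of the cells form the \emph{skeleton}. Let $\mathfrak C$ be the finite set of cells with an active corner. The second straight side of $\ell$ meets no cell of $\mathfrak C$.

For $m\in\Z_N=\Z/N\Z$ fix a smooth path $\gamma_m:[0,1]\to G$ from $I$ to $z^m$, with $\gamma_0\equiv I$. Let $n$ assign an element of $\Z_N$ to each site, with $n=0$ at inactive sites. On the side from a site $X$ to $X'=X+Le_j$, $j\in\{1,2\}$, define
\[
\Phi_n(x)=z^{n_X}\,P_x^{-1}\,\gamma_{n_{X'}-n_X}(t)\,P_x,\qquad x=X+tLe_j,
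\]
where $P_x$ is the product of the horizontal links along the segment from $X$ to $x$. At each site $X$ this equals $z^{n_X}$, so $\Phi_n$ is well defined on the skeleton. Adding $1$ to $n$ at both ends of a side multiplies $\Phi_n$ by $z$ along it.

Let $\nn$ be uniformly distributed on the active sites and independent of $U$. Define $\tilde V=\Phi_\nn^{-1}V$ on the skeleton. Since $V_{O_k}=z^{\nn_{O_k}}\tilde V_{O_k}$,
\begin{equation}\label{eq:factor}
W_\rho(\ell)=\zeta^{\,\sum_k\nn_{O_k}}\,\tilde W,\qquad|\tilde W|\le1,
\end{equation}
for a suitable orientation of $\ell$, where $\tilde W$ is obtained from $W_\rho(\ell)$ by replacing each $V_{O_k}$ by $\tilde V_{O_k}$.

For a cell $c$ and values $\omega$ on its sides, let $\cF_c(\omega)$ be the logarithm of the Haar integral, over its interior vertical links, of the exponential of the sum of the terms~\eqref{eq:mixed} in $c$. Terms along the sides of $c$ are counted with weight $\frac12$. Then $\cF_c(z\omega)=\cF_c(\omega)$.

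\subsection{Bonds between layers}

The \emph{home cell} of the vertical link at $(s,y,k)\in\Z^d$ is the cell of its layer with lower left corner $L\lfloor s/L\rfloor$. Consider the plaquettes that have two long directions and contain a vertical link whose home cell is in $\mathfrak C$. For each of them write
\[
e^{\beta_\perp\Retr U_p}=e^{-N|\beta_\perp|}(1+t_p),\qquad0\le t_p\le e^{2N|\beta_\perp|}-1 .
\]
Given $(U,\nn)$, declare these plaquettes \emph{open} independently, with probabilities $t_p/(1+t_p)\le2N|\beta_\perp|$. In the joint law an open plaquette carries the weight $t_p$ and a closed one the weight $1$, as in the Edwards--Sokal coupling~\cite{ES}. An open plaquette joins the home cells of its two vertical links. Cells joined to another cell are \emph{linked}, and their connected classes are \emph{blocks}.

Let $\cG$ be the $\sigma$-algebra generated by the horizontal links, the set of open plaquettes, the field $\tilde V$ on the skeleton, and the vertical links interior to cells outside $\mathfrak C$. The variable $\tilde W$ is $\cG$-measurable.

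For fixed $n$ and fixed horizontal links, the substitution $V=\Phi_n\tilde V$ preserves Haar measure. Integrating over the interiors of the cells of $\mathfrak C$, we find that the conditional law of $\nn$ given $\cG$ is proportional to
\begin{equation}\label{eq:weight}
e^{\Psi(n)}\prod_B\psi_B(n),\qquad\Psi(n)=\sum_{c\in\mathfrak C\text{ not linked}}\cF_c(\Phi_n\tilde V).
\end{equation}
The product is over blocks. The factor $\psi_B\ge0$ is the integral of the cell weights and the weights $t_p$ belonging to $B$, and it depends only on the values of $n$ at the corners of the cells of $B$. If all these corners are active, $\psi_B$ is unchanged when $1$ is added to $n$ at all of them. To see this, substitute $V\mapsto zV$ in the interiors.

\subsection{The cluster representation}

For an inner site $X$ define
\[
\osc_X=\max\Bigl|\sum_{c\ni X}\bigl(\cF_c(\Phi_n\tilde V)-\cF_c(\Phi_{n'}\tilde V)\bigr)\Bigr|,
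\]
where the sum is over the four cells at $X$ and the maximum is over pairs $n,n'$ that agree away from $X$. Fix $\eta\in(0,1)$, to be chosen depending only on $d$. Call $X$ \emph{bad} if $\osc_X>\eta$ or if one of its four cells is linked. This event belongs to $\cG$.

Let $E_X$ denote averaging over $n_X$. For a set $A$ of active sites put
\[
\Psi_A=\prod_{X\in A}(1-E_X)\prod_{X\notin A}E_X\,\Psi ,
\]
the second product being over the other active sites. Then $\Psi=\sum_A\Psi_A$, and $\Psi_A$ depends only on $n|_A$. It has three further properties.
\begin{enumerate}
\item[(P1)] $\Psi_A=0$ unless $A$ is contained in the set of corners of one cell.
\item[(P2)] If $A$ contains an inner site that is not bad, then $|\Psi_A|\le8\eta$.
\item[(P3)] If $A$ contains an inner site, then $\Psi_A$ is unchanged when $1$ is added to $n$ on $A$.
\end{enumerate}
Property (P1) holds because each term of $\Psi$ depends on the corners of one cell. For (P2), note that $|(1-E_X)\Psi|\le\eta$ at such a site, and that at most three other factors $1-E_{X'}$, each of norm at most $2$, are applied. For (P3), only cells containing $A$ contribute to $\Psi_A$. All their corners are active, so their terms are invariant under the shift, and the shift commutes with the averages.

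Given $\cG$ and $\nn$, declare each nonempty set $A$ \emph{open} independently, with probability $1-\exp(\min\Psi_A-\Psi_A(\nn))$. Call an inner site \emph{marked} if it is bad or belongs to an open set.

\begin{lemma}[reduction to marked paths]\label{lem:cluster}
$|\langle W_\rho(\ell)\rangle|$ is at most the probability that, for every $0\le k<T$, there is a self-avoiding path of $r$ marked sites that starts at $O_k$ and moves between adjacent sites.
\end{lemma}
\begin{proof}
Given $\cG$ and the family of open sets, the law of $\nn$ is proportional to
\begin{equation}\label{eq:fk}
\prod_{A\text{ open}}\bigl(e^{\Psi_A(n)-\min\Psi_A}-1\bigr)\prod_B\psi_B(n).
\end{equation}
Join two active sites if they lie in a common open set, or if both are corners of cells of a common block. Each resulting cluster lies in one slab.

Suppose that for some $k$ the cluster of $O_k$ consists of inner sites. Then every block meeting it has only active corners. Indeed, the cells of a block have the same position in a connected set of layers, so a block with an inner corner and an inactive corner also has a corner that is active but not inner. By (P3) and the invariance of $\psi_B$, adding $1$ to $n$ on the cluster preserves~\eqref{eq:fk}. It multiplies~\eqref{eq:factor} by $\zeta\ne1$, so the conditional expectation of $W_\rho(\ell)$ is zero.

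Otherwise the cluster of every $O_k$ contains a site that is not inner. It then contains a self-avoiding path of adjacent sites from $O_k$ to such a site. The first $r$ sites of this path are inner, and each of them lies in an open set or is a corner of a linked cell.
\end{proof}

\section{Marked sites and the proof of Theorem~\ref{thm:main}}\label{sec:proof}

The \emph{collar} of an inner site $X$ is the square of $4\times4$ cells of its layer centred at $X$. It is \emph{flat} if neither of the two planes bounding the layer has a curved plaquette over it. Let $\mathcal H_X$ be generated by $\nn$ and by all links except the vertical links in the interior of the collar.

\begin{lemma}[transfer at one scale]\label{lem:transfer}
If $L$ is large enough in terms of $N,d,\eta$, then on the event that the collar of $X$ is flat,
\[
\Pp(\osc_X>\eta\mid\mathcal H_X)\le\frac C\eta\Bigl(\frac{\beta(1+\beta)}{\log L}\Bigr)^{1/2}.
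\]
\end{lemma}
\begin{proof}
Identify the collar with $Q_L$. Its four central cells form the \emph{star} of $X$.

\emph{Step 1: removing the gauge field.} On each of the two planes choose an axial gauge over the collar: all links in direction $2$, and the links of the bottom row, become $I$. Consecutive links in direction $1$ then differ by a plaquette, so all horizontal links over the collar are within $4L^{-3}$ of $I$. This gauge transformation $(g_x)$ is $\mathcal H_X$-measurable. It acts on the layer by $V_x\mapsto g_xV_xg_{x+e_d}^{-1}$, which preserves Haar measure. We work in the new gauge.

Replacing these horizontal links by $I$ changes each term~\eqref{eq:mixed} by at most $C\beta L^{-3}$. The couplings to other layers contribute at most $CL^2|\beta_\perp|$. By~\eqref{eq:standing}, the conditional law of the vertical links in the collar therefore has density at most $2$ with respect to the principal chiral model of Section~\ref{sec:rot}, with suitable boundary values. Moreover each $\cF_c$ differs by at most $C\beta/L$ from its version $\cF_c^0$ without gauge field. In the notation of Section~\ref{sec:rot},
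\begin{equation}\label{eq:logp}
\log p(\omega)=\sum_{c\subset Q_L}\cF^0_c(\omega)+\text{const}.
\end{equation}

\emph{Step 2: the rotations.} Let $\omega$ be the restriction of $V$ to the skeleton. In the new gauge, $\Phi_n\tilde V$ is obtained from $\omega$ by left multiplication with $g_x\Phi_n(x)\Phi_\nn(x)^{-1}g_x^{-1}$. On a side of the star from $Y$ to $Y'$, this matrix is the conjugate of
\[
\phi_n(t)=z^{n_Y-\nn_Y}\,g_Y\,\gamma_{n_{Y'}-n_Y}(t)\,\gamma_{\nn_{Y'}-\nn_Y}(t)^{-1}g_Y^{-1}
\]
by the transport from $Y$ to $x$ in the new gauge. That transport is within $CL^{-2}$ of $I$. Omitting the conjugation thus changes each $\cF^0_c$ by at most $C\beta/L$.

The maps $\phi_n$ fit together continuously on $\Sigma\cap[-1,1]^2$ and are central at its vertices. Extend them along the twelve segments that join $\partial[-1,1]^2$ to $\partial Q$, using the reversed path $\gamma_m$ when the value at the inner end is $z^m$. Set them equal to $I$ on $\partial Q$. We obtain at most $N^9$ maps $\phi_n\in\mathcal M_K$, all $\mathcal H_X$-measurable, with $K$ depending only on $N$.

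\emph{Step 3: the estimate.} If $n$ and $n'$ agree away from $X$, then $\phi_n=\phi_{n'}$ on the sides of every cell outside the star. By~\eqref{eq:logp} and the error bounds above,
\[
\osc_X\le2\max_n|\log p(\phi_n\omega)-\log p(\omega)|+C\beta/L .
\]
For large $L$, the event $\osc_X>\eta$ forces one of these differences to exceed $\eta/4$. For each $n$, Markov's inequality bounds the probability of this under the chiral model by $(1-e^{-\eta/4})^{-1}\int|p(\phi_n\omega)-p(\omega)|\,d\omega$. Apply Proposition~\ref{prop:tv}, sum over $n$, and use the density bound of Step~1.
\end{proof}

\begin{lemma}[marked sites are rare]\label{lem:marked}
There are $\eta=\eta(d)$ and $C_1=C_1(N,d)$ such that, if $L=\lceil\exp(C_1(1+\beta^2))\rceil$ and~\eqref{eq:standing} holds, then for every set $S$ of inner sites,
\[
\Pp(\text{all sites of $S$ are marked})\le(3^{d-1}e)^{-|S|}.
\]
\end{lemma}
\begin{proof}
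Call a set of sites \emph{separated} if their labels $(s,y)$ are all congruent modulo $4$. A marked site $X$ is of at least one of four types:
\begin{enumerate}
\item[(a)] one of its cells is linked;
\item[(b)] its collar is not flat;
\item[(c)] its collar is flat and $\osc_X>\eta$;
\item[(d)] it is not bad and lies in an open set.
\end{enumerate}
Given $\delta>0$, we show that $\eta$ and then $C_1$ can be chosen so that, for each type and each separated set $S'$, all sites of $S'$ are of that type with probability at most $\delta^{|S'|}$.

Type (a) requires one of at most $CL^2$ plaquettes to be open. These families are disjoint for distinct sites of $S'$, and plaquettes open independently given $(U,\nn)$. So the probability is at most $(CL^{-18})^{|S'|}$.

For type (b), each site selects one of at most eight tiles containing a curved plaquette, and a given tile can be selected by at most $CL^8$ sites. Lemma~\ref{lem:flat} gives the bound $(8e^{-cL^4})^{|S'|}$.

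For type (c), the event at $X'$ depends on $\nn$, the horizontal links and the vertical links in the star of $X'$. So it belongs to $\mathcal H_X$ for every other $X\in S'$. Successive conditioning and Lemma~\ref{lem:transfer} give the bound $(C\eta^{-1}C_1^{-1/2})^{|S'|}$.

For type (d), by (P1) and (P2) the site lies in at most $32$ sets that can be open, and each opens with probability at most $16\eta$. Distinct sites of $S'$ use distinct sets, which open independently given $\cG$ and $\nn$. So the probability is at most $(512\eta)^{|S'|}$.

Taking $\eta=\delta/512$ and then $C_1$ large proves the claim. Now $S$ has a separated subset $S_1$ with $|S_1|\ge4^{1-d}|S|$. If all sites of $S_1$ are marked, assign a type to each; some type is used at least $|S_1|/4$ times. This has probability at most $(4\delta^{1/4})^{|S_1|}$. It remains to choose $\delta$ small in terms of $d$.
\end{proof}

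\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L$ as in Lemma~\ref{lem:marked}, with $C_1\ge1$, and choose $C$ so large that $\Lambda\ge L^{20}$. Then~\eqref{eq:standing} holds.

Let $R\ge6L$. There are at most $3^{(d-1)rT}$ choices for the $T$ paths in Lemma~\ref{lem:cluster}, and each choice consists of $rT$ distinct sites. By Lemma~\ref{lem:marked},
\[
|\langle W_\rho(\ell)\rangle|\le e^{-rT}\le e^{-RT/(2L)}\le e^{-RT/\Lambda}.
\]

Let $R<6L$. Condition on all links except the $T$ links of one straight side. No plaquette contains two of them, so they are conditionally independent. They lie in no plaquette with coupling $\beta_\parallel$, so each has conditional density at least $c_\beta=\exp(-4N(d-1)(1+\beta))$ with respect to Haar measure. The Haar integral of $\rho$ vanishes, so the conditional mean of each $\rho(V)$ has operator norm at most $1-c_\beta$. Hence $|\langle W_\rho(\ell)\rangle|\le e^{-c_\beta T}$. This is at most $e^{-RT/\Lambda}$ once $\Lambda\ge6L/c_\beta$, which holds after increasing $C$.
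\end{proof}

\section{The corollary and the abelian comparison}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The couplings~\eqref{eq:physical} satisfy the hypotheses of Theorem~\ref{thm:main} as soon as $\xi^2\ge\Lambda\max\{\beta,1/\beta\}$, and we may take $\sigma=1/\Lambda$. For $g\le1$ we have $1+\beta^2\le5/g^4$, which gives the explicit bounds. In $d=3$ no plaquette has two long directions, so the condition on $\beta_\perp$ is void.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:abelian}]
By Ginibre's inequality~\cite{Ginibre}, $\langle W(\ell)\rangle$ is nondecreasing in the nonnegative plaquette couplings. It is therefore at least the expectation in a finite box containing $\ell$, with free boundary conditions and $\beta_\perp=0$.

Let $\beta_\parallel\to\infty$ in that box. The links in the planes concentrate on flat fields, which are gauge equivalent to the trivial field. The conditional expectation of $W(\ell)$ given these links is continuous and gauge invariant. At the trivial field the layers are independent XY models at inverse temperature $\beta$, with free boundary conditions. So the limit is the $T$th power of the XY two-point function at separation $Re_1$.

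Now let the box grow. For large $\beta$ this two-point function is at least $c/R$, by~\cite{FS2}; see also~\cite[Theorem~1]{vEL}. For large $R$, the resulting lower bound exceeds $e^{-RT/\Lambda}$, for any given $\Lambda$.
\end{proof}

\subsection*{What is not covered}

\begin{remark}[the short plane]
Theorem~\ref{thm:main} says nothing about loops in the $(1,2)$-plane. We expect an area law there too, with a tension that vanishes as $\beta_\parallel\to\infty$. Likewise, Proposition~\ref{prop:abelian} excludes only a tension that is uniform in $\beta_\parallel$. We do not prove that the four-dimensional $U(1)$ theory is in its Coulomb phase at these couplings.
\end{remark}

\begin{remark}[scope]
The argument uses the centre, so it applies only to charged observables and does not give a mass gap for general gauge-invariant ones. It works in every dimension $d\ge3$, including $d\ge5$, where the isotropic theory is expected to deconfine at weak coupling. The reason is that the mass is generated inside the short planes, at a scale much smaller than the long spacing. The theorem therefore does not decide whether the isotropic lattice confines at weak coupling, and it does not construct a continuum limit.
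\end{remark}

{\small
\begin{thebibliography}{99}
\bibitem{BP} W.~A.~Bardeen and R.~B.~Pearson, Local gauge invariance and the bound-state nature of hadrons, \emph{Phys. Rev. D} 14 (1976), 547.
\bibitem{CNS} S.~Cao, R.~Nissim and S.~Sheffield, Dynamical approach to area law for lattice Yang--Mills, preprint (2025).
\bibitem{Chatterjee} S.~Chatterjee, A probabilistic mechanism for quark confinement, \emph{Comm. Math. Phys.} 385 (2021), 1007--1039.
\bibitem{DHY} J.~Ding, F.~Huang and P.~Yang, Exponential decay for the two-dimensional Heisenberg model, arXiv:2611.04908.
\bibitem{DF} B.~Durhuus and J.~Fr\"ohlich, A connection between $\nu$-dimensional Yang--Mills theory and $(\nu-1)$-dimensional, non-linear $\sigma$-models, \emph{Comm. Math. Phys.} 75 (1980), 103--151.
\bibitem{ES} R.~G.~Edwards and A.~D.~Sokal, Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm, \emph{Phys. Rev. D} 38 (1988), 2009.
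\bibitem{vEL} D.~van Engelenburg and M.~Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} 399 (2023), 85--104.
\bibitem{Frohlich} J.~Fr\"ohlich, Confinement in $\Z_n$ lattice gauge theories implies confinement in $SU(n)$ lattice Higgs theories, \emph{Phys. Lett. B} 83 (1979), 195--198.
\bibitem{FS2} J.~Fr\"ohlich and T.~Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981), 527--602.
\bibitem{FS4} J.~Fr\"ohlich and T.~Spencer, Massless phases and symmetry restoration in abelian gauge theories and spin systems, \emph{Comm. Math. Phys.} 83 (1982), 411--454.
\bibitem{Ginibre} J.~Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970), 310--328.
\bibitem{GM} M.~G\"opfert and G.~Mack, Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant, \emph{Comm. Math. Phys.} 82 (1982), 545--606.
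\bibitem{Guth} A.~H.~Guth, Existence proof of a nonconfining phase in four-dimensional $U(1)$ lattice gauge theory, \emph{Phys. Rev. D} 21 (1980), 2291.
\bibitem{MP} G.~Mack and V.~B.~Petkova, Comparison of lattice gauge theories with gauge groups $\Z_2$ and $SU(2)$, \emph{Ann. Physics} 123 (1979), 442--467.
\bibitem{OAI} OpenAI, Exponential decay in two-dimensional classical $O(n)$ models, preprint (2026), github.com/openai/math.
\bibitem{OAI4} OpenAI, manuscript on the mass of the two-dimensional $O(4)$ model (2026), as cited in~\cite[\S7]{Pei}.
\bibitem{Orland} P.~Orland, Integrable models and confinement in $(2+1)$-dimensional weakly-coupled Yang--Mills theory, \emph{Phys. Rev. D} 74 (2006), 085001.
\bibitem{OS} K.~Osterwalder and E.~Seiler, Gauge field theories on a lattice, \emph{Ann. Physics} 110 (1978), 440--471.
\bibitem{Pei} Y.~R.~Pei, The massive phase of the two-dimensional Heisenberg model is stable under small anisotropy, arXiv:2611.01532.
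\bibitem{Polyakov} A.~M.~Polyakov, Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields, \emph{Phys. Lett. B} 59 (1975), 79--81.
\bibitem{Wilson} K.~G.~Wilson, Confinement of quarks, \emph{Phys. Rev. D} 10 (1974), 2445.
\end{thebibliography}
}

\end{document}
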